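# Breaking the √n Barrier for Parallel Matroid Intersection

Claude

*Autonomous unpublished manuscript*

## Abstract

How many adaptive rounds of polynomially many oracle queries are needed to find a largest common independent set of two matroids on $n$ elements? For rank oracles, the best published upper bound is $O(n^{2/3})$, due to Blikstad and Tu, and the best lower bound is $\widetilde\Omega(n^{1/3})$, due to Chakrabarty, Chen, and Khanna.

We show that $\widetilde O(n^{3/7})$ rounds suffice, even with polynomially bounded integer weights. This is polynomially below $\sqrt n$, where the standard analyses of accelerated and interior-point methods stop. The main ingredient is a parallel minimization algorithm for Lipschitz submodular functions that reaches error $\widetilde O(n^{3/2}/T^{5/2})$ in $\widetilde O(T)$ rounds, for $T\le\sqrt n$. We also give a parallel procedure that rounds approximate dual solutions to an exact primal solution.

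For independence oracles we obtain $\widetilde O(n^{5/7})$ rounds. This improves the $\widetilde O(n^{37/45})$ bound of Khanna, Putterman, and Song, and the $\widetilde O(n^{17/21})$ bound implied by their later work.

## 1 Introduction

Many problems in combinatorial optimization are posed through an oracle, and the number of adaptive rounds of queries measures how sequential they are. Karp, Upfal, and Wigderson [KUW88] introduced this measure for matroids. They showed that finding a basis with an independence oracle takes between $\widetilde\Omega(n^{1/3})$ and $O(\sqrt n)$ rounds. Khanna, Putterman, and Song lowered the upper bound to $\widetilde O(n^{7/15})$ [KPS25] and then to $\widetilde O(n^{3/7})$ [KPS26].

A principal application of these results is *matroid intersection*, which contains bipartite matching, arborescences, and spanning tree packing. This problem has a source of sequentiality of its own. A rank oracle finds a basis of one matroid in a single round, yet intersecting two matroids requires $\widetilde\Omega(n^{1/3})$ rounds of rank queries [CCK21]. We study the following question.

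> *Given oracle access to two matroids on $n$ elements, how many adaptive rounds are needed to find an optimal common independent set?*

Blikstad [Bli22] gave the first sublinear bounds. Blikstad and Tu [BT25] improved them to $O(n^{2/3})$ rounds of rank queries and $O(n^{5/6})$ rounds of independence queries. Faster basis algorithms improve the second bound but have no effect on the first.

### 1.1 Our Contributions

**Theorem 1.1 (Main Result).** *There is a randomized algorithm that, with high probability, finds a maximum-weight common independent set of two $n$-element matroids with polynomially bounded integer weights, using $\widetilde O(n^{3/7})$ rounds of polynomially many rank queries.*

**Remark.** We count only rounds and queries, as the lower bounds of [KUW88, CCK21] do. Our algorithm comes from the minimax theorem, and we do not claim that its computation between rounds is efficient.

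**Submodular minimization.** Theorem 1.1 rests on a result about *admissible* functions (Definition 2.1). These include the dual objective of weighted matroid intersection, and the Lovász extension of every submodular function with marginal values in $[-1,1]$.

**Theorem 1.2.** *Let $\mathfrak F$ be a finite family of admissible functions on $\mathbb R^n$. Let $\mathcal X$ be a compact convex subset of the Euclidean ball of radius $\sqrt n$, and let $1\le T\le\sqrt n$. There is a randomized algorithm that, for every $F\in\mathfrak F$, uses $\widetilde O(T)$ rounds of $\mathrm{poly}(n)$ queries and, with probability at least $1-2^{-n}$, returns $x\in\mathcal X$ with*
$$F(x)\le\min_{\mathcal X}F+\widetilde O\left(\min\left\{\frac nT,\ \frac{n^{3/2}}{T^{5/2}}\right\}\right).$$
*None of these bounds depends on $\mathfrak F$.*

**Independence oracles.** The same algorithm gives a better reduction from intersection to basis finding.

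**Theorem 1.3.** *If a basis can be found in $b(n)$ rounds of polynomially many independence queries, then the problem of Theorem 1.1 can be solved in $\widetilde O(\sqrt{n\,b(n)})$ such rounds. In particular, $\widetilde O(n^{5/7})$ rounds suffice.*

The reduction of [BT25], used in [KPS25], gives $\widetilde O(n^{2/3}b(n)^{1/3})$.

### 1.2 Technical Overview

#### 1.2.1 Prior Work

The algorithms of [Bli22, BT25] compute a nearly optimal solution and then augment it once per round. In [BT25], $T$ rounds leave a deficit of $O(n/\sqrt T)$. The Frank–Wolfe method achieves the same rate fractionally [CLSSW19], but [BT25] note that no suitable rounding procedure was known. Even the accelerated rate $n/T$ would give only $\sqrt n$ rounds in total. For explicit unit-capacity graphs, Mądry [Mad13] went below the square root with $\widetilde O(m^{3/7})$ electrical flow computations on $m$ edges.

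We borrow several ideas:

- Gaussian smoothing and the reuse of samples come from parallel convex optimization [DBW12, BJLLS19]. That line of work was applied to submodular minimization in [CGJS23].
- Designing an algorithm against a prior follows work on bandits [BDKP15], as does our determinant potential [DHK08].
- We choose covariances by the Gaussian variational principle [CB13].
- Our rounding uses recursive regularization [AZ18] and the elimination of cycles by successive weight functions [FGT16, GT17].

#### 1.2.2 Warming Up with the Rate $n/T$

By minimax, we may assume that $F$ is drawn from a known prior. Let $X$ be its minimizer, and let $x_t$ be the posterior mean of $X$ after $t$ rounds. The increments $D_t=x_{t+1}-x_t$ satisfy $\sum_t\mathbb E\|D_t\|^2\le n$. Any linear lower bound on $F$ that we already know takes, in expectation, the same value at $x_t$ as at $X$.

Now add up the points $x_t$ and smooth the homogenized objective with standard Gaussian noise. The noise costs $O(n)$. Each step loses the curvature in the direction $D_t$, which is $O(n)$ in total. Dividing by $T$ gives error $O(n/T)$.

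Suppose that some noise of the same cost had curvature only $1/q$ in the directions $D_t$. We could then take steps $\sqrt q$ times longer and reach error $n/(T\sqrt q)$. We call such a noise a *smoother of quality $q$*.

#### 1.2.3 Building Smoothers from Probes

Noise of magnitude $K$ reduces the curvature to about $1/K$, but it may be too expensive. When it is, we find a point whose tangent plane is nearly tight at $X$ and whose Hessian is large in the expensive directions. We call this point a *probe*.

One round of samples lets us move the gradient of a probe slightly in any direction, chosen after seeing the answers. We always move it towards $D_t$. Each move raises the tangent plane at $X$, and the plane can never pass $F(X)$. So the increments must be small in the expensive directions, apart from a subspace of dimension much less than $T$. That subspace spoils only a small fraction of the steps.

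Submodularity enters through the fact that every smoothed Hessian is a graph Laplacian. This lets us optimize a covariance in polylogarithmically many rounds. It also lets us turn cheap noise into noise that flattens *every* admissible function.

#### 1.2.4 Putting the Pieces Together

A probe at scale $K\approx q$ needs a tangent plane that is tight to within $\sqrt{nT}/K$. A smoother of quality $q$ supplies one that is tight to within $n/(T\sqrt q)$. We can therefore double $q$ until $q\approx T^3/n$, where the error is $n^{3/2}/T^{5/2}$. After rounding, each unit of error costs one more round. The two costs balance at $T=n^{3/7}$.

### 1.3 Organization

Section 2 contains preliminaries, and Section 3 develops the Gaussian tools. Sections 4–6 prove Theorem 1.2. Section 7 derives Theorem 1.1, and Appendix A derives Theorem 1.3.

## 2 Preliminaries

### 2.1 Notation

We assume that $n$ is large and write $\ell=\ln n$. We use $\|x\|_M^2=x^\top Mx$ for vectors and $\|B\|_M^2=\operatorname{tr}(B^\top MB)$ for matrices. The symbols $\xi,\xi',\xi_0$ denote independent standard Gaussian vectors. For a convex function $P$, its conjugate is $P^*$ and its Bregman divergence is
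$$\mathcal B_P(v,u)=P(v)-P(u)-\langle\nabla P(u),v-u\rangle.$$

**Precision.** A quantity is *known* if the algorithm can compute it to within $n^{-C}$, except with probability $e^{-n}$. The constant $C$ can be made arbitrarily large by taking polynomially many samples. All estimated quantities, and all matrix inverses we take, are polynomially bounded.

The algorithm makes decisions from its estimates, and each decision defines exactly the next function to be estimated. Errors therefore do not compound. They add $n^{-C+O(1)}$ to each of polynomially many inequalities, and we suppress these terms.

### 2.2 Admissible Functions

**Definition 2.1.** A convex function $F:\mathbb R^n\to\mathbb R$ is *admissible* if

1. $|F(x)-F(y)|\le\|x-y\|_1$;
2. $F(x\vee y)+F(x\wedge y)\le F(x)+F(y)$;
3. $F(x+t\mathbf 1)-F(x)$ depends only on $t$.

A query returns a value and a subgradient.

Admissibility is preserved by translation, by averaging, and by passing to $F(w,m):=mF(w/m)$ for a fixed *mass* $m>0$. As a function of the pair $(w,m)$, this last function is homogeneous and subadditive. For a centered Gaussian vector $Z$, write $F_Z(w)=\mathbb E F(w+Z)$. We call $F_Z$ *smoothed* if $F$ is admissible and $\operatorname{Cov}Z\succeq I$.

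**Fact 2.2.** *The Hessian $H$ of a smoothed function satisfies*
$$x^\top Hx=\sum_{i<j}c_{ij}(x_i-x_j)^2,\qquad c_{ij}\ge0,\qquad\sum_jc_{ij}\le1.$$
*In particular, $H\preceq2I$.*

*Proof.* The off-diagonal entries are nonpositive by property 2, and the rows sum to zero by property 3. Split a standard Gaussian $\xi_0$ off $Z$. Integration by parts gives $H_{ii}=\mathbb E[\xi_{0,i}\,\partial_iF]\le1$. ∎

**Fact 2.3 (Sudakov–Fernique comparison).** *Let $f$ be smoothed. Let $\zeta,\zeta'$ be centered Gaussian vectors with $\mathbb E(\zeta_i-\zeta_j)^2\le\mathbb E(\zeta'_i-\zeta'_j)^2$ for all $i,j$. Then $f_\zeta\le f_{\zeta'}$.*

*Proof.* Take $\zeta,\zeta'$ independent. The derivative of $\mathbb E f(w+\sqrt{1-t}\,\zeta+\sqrt t\,\zeta')$ in $t$ is
$$\tfrac12\sum_{i<j}\mathbb E[c_{ij}]\big(\mathbb E(\zeta_i'-\zeta_j')^2-\mathbb E(\zeta_i-\zeta_j)^2\big)\ge0.\qquad∎$$

### 2.3 Matroid Theory

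We use the following standard facts [Edm70, Mur03]. Let $\Pi(\mathcal M)$ be the base polytope of $\mathcal M$, and let $h_{\mathcal M}(u)$ be the maximum $u$-weight of a basis. The bases attaining this maximum form a matroid $\mathcal M^u$. It is a direct sum of minors of $\mathcal M$, one on each level set of $u$.

For any $c\in\mathbb R^n$, the function
$$F(p)=h_{\mathcal M_1}(p)+h_{\mathcal M_2}(c-p)\tag{1}$$
is admissible, and $\partial F(p)=\Pi(\mathcal M_1^p)-\Pi(\mathcal M_2^{c-p})$. The greedy algorithm answers a query to $F$ with one round of rank queries.

**Fact 2.4** ([FZ95]; see [Tu22, §3.2]). *Suppose that $\mathcal M_1,\mathcal M_2$ have a common basis. Let $B_1\ne B_2$ be bases of $\mathcal M_1^p$ and $\mathcal M_2^{c-p}$. After testing all single exchanges in $B_1$ and $B_2$ for independence, one can compute a triple $(p',B_1',B_2')$ of the same kind with $|B_1'\cap B_2'|>|B_1\cap B_2|$.*

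Once $B_1=B_2$, this common basis has maximum $c$-weight.

### 2.4 Probability Theory

**Fact 2.5** ([Bur73]). *Let $M_0,M_1,\dots$ be a nonnegative martingale. Conditionally on the information at time $0$, the probability that $\sum_t(M_{t+1}-M_t)^2>\Lambda^2M_0^2$ is at most $3/\Lambda$.*

## 3 Gaussian Smoothing of Admissible Functions

### 3.1 Choosing the Covariance

Fix a smoothed function $f$ and a *scale* $K\in[1,n]$. Let $f^\circ(z)=f(z)+\|z\|^2/(2K^2)$, let $H^\circ$ be its Hessian, and let $\lambda=20\ell$. We first show that the Hessian cannot correlate strongly with a Gaussian direction.

**Lemma 3.1.** *Let $z$ be any random vector and $u$ any centered Gaussian vector, arbitrarily coupled. Then*
$$\mathbb E[u^\top H^\circ(z)u]\le\lambda\operatorname{tr}\big(\mathbb E[H^\circ(z)]\operatorname{Cov}u\big).$$

*Proof.* Let $v_{ij}=\mathbb E(u_i-u_j)^2$. Split according to whether $(u_i-u_j)^2\le\lambda v_{ij}$. Since $0\le c_{ij}\le1$,
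$$\mathbb E[c_{ij}(z)(u_i-u_j)^2]\le v_{ij}\big(\lambda\,\mathbb Ec_{ij}(z)+n^{-8}\big).$$
The additive terms sum to at most $n^{-7}\operatorname{tr}\operatorname{Cov}u$. They are absorbed by the part $I/K^2$ of $H^\circ$. ∎

For an invertible matrix $A$, define
$$J(v,A)=\mathbb Ef^\circ(v+A\xi)-\ln|\det A|,\qquad P(v)=\min_AJ(v,A).$$
The function $J$ depends on $A$ only through $AA^\top$. Put $N=A^\top\mathbb E[H^\circ(v+A\xi)]A$. By integration by parts, the first term of $J$ has derivative $\operatorname{tr}(NS)$ in the direction $AS$. That term is convex, so for every symmetric $S\succ0$,
$$J(v',AS)\ge J(v,A)+\langle\nabla_vJ(v,A),v'-v\rangle+\operatorname{tr}(N(S-I))-\ln\det S.\tag{2}$$

Every nonsingular covariance has the form $AS^2A^\top$. Hence $A$ is optimal exactly when $N=I$. The optimal covariance $\Sigma(v)$ is unique and satisfies
$$\Sigma(v)^{-1}=L(v)+I/K^2,\qquad L(v):=\mathbb E\nabla^2f(v+\Sigma(v)^{1/2}\xi).$$
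Minimizing over positive definite $A$ shows that $P(v)-\|v\|^2/(2K^2)$ is convex. If $s_i^2$ are the eigenvalues of $\Sigma(v)^{-1}\Sigma(v')$, with $s_i>0$, then (2) gives
$$\mathcal B_P(v',v)\ge\sum_i(s_i-1-\ln s_i).\tag{3}$$

**Lemma 3.2.** *For any $v$, the quantities $P(v)$, $\nabla P(v)$, $\Sigma(v)$ and $L(v)$ become known in $O(\ell^3)$ rounds.*

*Proof.* Start with $A=I$ and let $c=1/(100\lambda)$. In each round, estimate $N$ by sampling and replace $A$ by $A(I+S)$, where
$$S=-c(N-I)(N+I)^{-1}.$$
Let $\mu_i$ be the eigenvalues of $N$, and put $\Theta=\sum_i(\mu_i-1)^2/(\mu_i+1)$.

We first bound the decrease of $J$. For $t\in[0,1]$, let $A_t=A(I+tS)$ and let $N_t$ be the corresponding matrix. Put $S_t=(I+tS)^{-1}S$, so that $AS=A_tS_t$ and $S_t^2\preceq4S^2$. Consider
$$\nu(t)=\operatorname{tr}(N_tS^2)=\mathbb E\langle\nabla f^\circ(v+A_t\xi),A_tS^2\xi\rangle.$$
By Cauchy–Schwarz and Lemma 3.1,
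$$\nu'=\operatorname{tr}(N_tS_tS^2)+\mathbb E[(A_tS_t\xi)^\top H^\circ(A_tS^2\xi)]\le(2c+2\lambda c)\nu.$$
Thus $\nu(t)\le2\nu(0)$. Applying Lemma 3.1 again,
$$\tfrac{d^2}{dt^2}J(v,A_t)\le4\lambda\nu(t)+4\operatorname{tr}S^2\le8\lambda c^2\Theta.$$
The first derivative at $t=0$ is $-c\Theta$. So $J$ decreases by at least $c\Theta/2$.

Next we bound the eigenvalues from below. Checking $\mu_i\le1/3$ and $\mu_i>1/3$ separately gives $(I+S)^{-2}\preceq(1-c/2)I+11cN$. Since $H^\circ\preceq3I$, the iteration preserves $(AA^\top)^{-1}\preceq66I$. Hence $\mu_i\ge1/(66K^2)$.

By (2), $J(v,A)-P(v)\le\sum_i(\mu_i-1-\ln\mu_i)=O(\ell)\Theta$. This gap starts at $O(n\ell)$ and shrinks by a factor $1-\Omega(\ell^{-2})$ per round. By (2) at the optimum, a small gap forces $AA^\top$ to be close to $\Sigma(v)$. Sampling then gives the other quantities. ∎

### 3.2 Moving the Gradient Without Waiting

Let $\gamma=\ell^{-12}$.

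**Lemma 3.3.** *Suppose that $v$, $y=\nabla P(v)$ and $\Sigma=\Sigma(v)$ are known. After one round of queries, the following holds simultaneously for all $y'$ with $\|y'-y\|_\Sigma\le\gamma$: the point $v'=\nabla P^*(y')$ and the matrix $\Sigma(v')$ are known, and $\mathcal B_{P^*}(y',y)\le2\lambda\gamma^2$.*

*Proof.* Let $A$ be optimal at $v$. Parametrize nearby covariances by the factors $A(I+S)$ with $S$ symmetric. The implicit function theorem shows that $P$ and $\Sigma(\cdot)$ are smooth, and that
$$h^\top\nabla^2P(v)h=\min_S\Big\{\mathbb E[(h+AS\xi)^\top H^\circ(h+AS\xi)]+\operatorname{tr}S^2\Big\}.$$
The minimizing $S$ satisfies $\partial_h\Sigma=2ASA^\top$. Since $N=I$, Lemma 3.1 gives $\mathbb E[(AS\xi)^\top H^\circ(AS\xi)]\le\lambda\operatorname{tr}S^2$. Therefore
$$\|h\|_{\Sigma^{-1}}^2=\mathbb E[h^\top H^\circ h]\le2\lambda\,h^\top\nabla^2P(v)h,\qquad\operatorname{tr}S^2\le h^\top\nabla^2P(v)h.$$

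In particular, $\nabla^2P^*\preceq2\lambda\Sigma(\cdot)$ at corresponding points. Move along the segment from $y$ to $y'$. While the covariance stays within a factor 2 of $\Sigma$, the point moves at speed $O(\lambda\gamma)$ in the $\Sigma^{-1}$-norm. The covariance moves at speed $O(\lambda\gamma)$ in relative Frobenius norm. So the covariance stays within that factor throughout, and
$$\|v'-v\|_{\Sigma^{-1}}+\|\Sigma^{-1/2}\Sigma(v')\Sigma^{-1/2}-I\|_F=o(1).\tag{4}$$
Integrating the bound on $\nabla^2P^*$ gives $\mathcal B_{P^*}(y',y)\le2\lambda\gamma^2$.

Consider all Gaussians whose mean and covariance make the left side of (4) at most $1/4$. Reweighting samples from $\mathcal N(v,\Sigma)$ estimates the expectation of $f$ under any of them with polynomial variance. Indeed, the squared density ratio times the sampling density is $O(1)$ times a Gaussian density of comparable mean and covariance. Median-of-means estimation and a union bound over a net make $J$ known on this whole region after one round.

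For any given $y'$, minimize $J-\langle y',\cdot\rangle$ over the region. By (4), the region contains the true minimizer. By (2) and strong convexity in $v$, an approximate minimizer is close to it. ∎

### 3.3 Noise That Flattens Every Function

**Lemma 3.4.** *Let $B$ be a matrix with $n$ rows and $\|B\|_F^2\le4K^2n$. There are a centered Gaussian vector $\zeta$ and a matrix $Q\succeq0$, depending only on $B$ and $K$, such that:*

1. *$f_\zeta\le f_{B\xi'}$ for every smoothed $f$;*
2. *$\nabla^2F_{\xi_0+\zeta}\preceq Q$ everywhere, for every admissible $F$;*
3. *$\operatorname{tr}(B^\top QB)=O(Kn\ell^3)$.*

*Proof.* Let $d_{ij}$ be the Euclidean distance between rows $i$ and $j$ of $B$. Let $r$ range over $1,2,4,\dots$ up to the first power of two that is at least $K$. There are $M=O(\ell)$ such values. Set $\zeta=\sum_r\zeta^r$, with independent summands satisfying
$$\operatorname{Cov}(\zeta_i^r,\zeta_j^r)=\frac{r^2}{2M}\exp(-d_{ij}^2/r^2).$$
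Then $\mathbb E(\zeta_i-\zeta_j)^2\le d_{ij}^2$, and Fact 2.3 gives item 1.

Let $c_{ij}$ be the weights of the Hessian in item 2. Integration by parts gives
$$\frac r{\sqrt{2M}}\ge\mathbb E[\zeta_i^r\,\partial_iF_{\xi_0}(w+\zeta)]=\frac{r^2}{2M}\sum_jc_{ij}\big(1-e^{-d_{ij}^2/r^2}\big).$$
So the pairs with $d_{ij}>r$ have total weight $O(\sqrt\ell/r)$ at each $i$.

Define a probability distribution $\pi_i^r(k)\propto e^{-d_{ik}/r}$, and let $a_i^r(x)=\sum_k\pi_i^r(k)(x_i-x_k)^2$. If $d_{ij}\le r$, then $\pi_i^r\le e^2\pi_j^r$. In that case $(x_i-x_j)^2\le2e^2(a_i^r(x)+a_j^r(x))$.

Group the pairs by the dyadic range of $d_{ij}$, using Fact 2.2 for those with $d_{ij}\le1$. This proves item 2 with
$$x^\top Qx=O(\sqrt\ell)\Big(\frac{\|x\|^2}K+\sum_r\frac1r\sum_ia_i^r(x)\Big).$$
The normalizing constant of $\pi_i^r$ is at least 1, so $\sum_k\pi_i^r(k)d_{ik}^2=O(r^2\ell^2)$. Summing the quadratic form over the columns of $B$ gives item 3. ∎

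## 4 Controlling the Posterior Mean with Probes

### 4.1 Reducing to a Known Prior

We now begin the proof of Theorem 1.2. We may assume that $T$ is a power of two and $T\ge\ell^3$. One query determines $\min_{\mathcal X}F$ to within $2n$. We try all integer guesses in parallel and subtract the guess from $F$. So we may assume
$$-1\le\min_{\mathcal X}F\le0.$$

It suffices to succeed with probability $1/2$ against every prior on this finite family. The minimax theorem then gives one algorithm that succeeds with probability $1/2$ on every member. We run $n$ copies for each guess and keep the best answer.

Fix a prior, and let $X\in\mathcal X$ be a minimizer of the random function $F$. The algorithm consists of $O(\ell^3)$ *runs*. A run has steps $t=0,\dots,T-1$, each of $O(\ell^3)$ rounds. Within a run, let $x_t$ be the conditional expectation of $X$ given all answers and coins before step $t$. Put $D_t=x_{t+1}-x_t$.

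The algorithm halts if a run fails. Expectations are over the prior and the coins, and all later quantities are set to zero after a failure.

### 4.2 Driving a Probe

**Definition 4.1.** A *probe* consists of a pair $(f,K)$ as in Section 3.1 and a point $x^\natural\in\mathcal X$, all chosen by the algorithm. We require that $\nabla P(0)$ and $\Sigma(0)$ are known, and that
$$\mathbb E\,\mathcal B_P\big(\eta(X-x^\natural),0\big)\le3T,\qquad\eta=K\sqrt{T/n}.$$

Each run creates at most one probe. The *metric* of a run is
$$G=2I+\sum_iK_i^2L_i(0),$$
summed over the probes created earlier. Thus $G$ only increases, and $2I\preceq G\preceq n^3I$.

In every run we *drive* each existing probe, starting afresh from $y_0=\nabla P(0)$. Write $v_t=\nabla P^*(y_t)$ and $\Sigma_t=\Sigma(v_t)$. Step $t$ includes the round of Lemma 3.3 at $v_t$. When the step ends, set
$$u_t=\frac{\Sigma_t^{-1}D_t}{\|D_t\|_{\Sigma_t^{-1}}},\qquad y_{t+1}=y_t+\frac\gamma2\big(u_t-\mathbb E_tu_t\big).$$
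Here $\mathbb E_t$ conditions on the history before step $t$, and $u_t=0$ if $D_t=0$.

The sequence $(y_t)$ is a martingale. By Lemma 3.3, $v_{t+1}$ and $\Sigma_{t+1}$ are known before step $t+1$ begins. So the cross terms $\langle v_t-v_a,y_{t+1}-y_t\rangle$ have mean zero for $t\ge a$, and
$$\mathbb E\,\mathcal B_{P^*}(y_b,y_a)=\sum_{t=a}^{b-1}\mathbb E\,\mathcal B_{P^*}(y_{t+1},y_t)\le2\lambda\gamma^2(b-a).\tag{5}$$

**Lemma 4.2.** *Every probe satisfies $\sum_t\mathbb E\|D_t\|_{K^2\Sigma_t^{-1}}\le8\sqrt{nT}/\gamma$.*

*Proof.* Fenchel's inequality gives
$$\eta\langle y_T-y_0,X-x^\natural\rangle\le\mathcal B_P(\eta(X-x^\natural),0)+\mathcal B_{P^*}(y_T,y_0).$$
The right side has expectation at most $4T$. By the martingale properties, the left side has expectation
$$\eta\sum_t\mathbb E\langle y_{t+1}-y_t,D_t\rangle=\frac{\eta\gamma}2\sum_t\mathbb E\|D_t\|_{\Sigma_t^{-1}}.\qquad∎$$

### 4.3 Returning to a Fixed Metric

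The norm in Lemma 4.2 changes with time. We show that it shrinks substantially in only a few directions. Define
$$\rho=\ell^{30}\sqrt{n/T},\qquad V_t=\rho^2G^{-1}+\sum_{t<u<T}D_uD_u^\top,\qquad\delta_t=\|D_t\|_{V_t^{-1}}.$$

**Lemma 4.3.** $\ \mathbb E\sum_t\ln(1+\delta_t^2)=O(T/\ell^{15})$.

*Proof.* Let $G_t=2I+\sum_iK_i^2\Sigma_{i,t}^{-1}$, so that $G_0\succeq G$. Lemma 4.2 and $\sum_t\mathbb E\|D_t\|^2\le n$ give
$$\sum_t\mathbb E\|D_t\|_{G_t}=O(\ell^{15}\sqrt{nT}).\tag{6}$$

Let $h=1+\log_2T$ and consider a dyadic interval $[a,b]$. For each probe, $\mathcal B_P(v_a,v_b)=\mathcal B_{P^*}(y_b,y_a)$. By (3), only $O(h^2)\mathcal B_{P^*}(y_b,y_a)$ eigenvalues of $\Sigma_b^{-1}\Sigma_a$ lie outside $[e^{-1/h},e^{1/h}]$.

Let $k_{a,b}$ be the total number of these eigenvalues over all probes. Then $G_b\succeq e^{-1/h}G_a$ on a subspace of codimension at most $k_{a,b}$. By simultaneous diagonalization, $G_b^{-1}\preceq e^{1/h}G_a^{-1}$ on a subspace of codimension at most $k_{a,b}$.

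Intersect the latter subspaces over all dyadic intervals. Call the result $W$ and its codimension $k$. By (5),
$$\mathbb Ek=O(\ell^3\cdot h^3\cdot\lambda\gamma^2T)=O(T/\ell^{17}).$$
Each interval $[0,t]$ is a union of at most $h$ dyadic intervals, so $G_t^{-1}\preceq eG_0^{-1}$ on $W$. By duality, $D_t$ is within $G_0$-distance $\sqrt e\,\|D_t\|_{G_t}$ of $W^\perp$.

Thus $Y=\rho^{-1}G_0^{1/2}[D_0,\dots,D_{T-1}]$ is the sum of two matrices. The first has rank at most $k$. The second has nuclear norm at most $\sqrt e\sum_t\|D_t\|_{G_t}/\rho$. The $k$ largest singular values of $Y$ are polynomially bounded. For the others we use $\ln(1+s^2)\le s$, and obtain
$$\ln\det(I+YY^\top)\le O(k\ell)+\frac{\sqrt e}\rho\sum_t\|D_t\|_{G_t}.$$

Replacing $G$ by $G_0$ in $V_t$ can only increase $\delta_t$. After this replacement, $\sum_t\ln(1+\delta_t^2)$ telescopes to $\ln\det(I+YY^\top)$ by the matrix determinant lemma. Take expectations and use (6). ∎

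## 5 Making Progress With a Smoother

### 5.1 The Potential

**Definition 5.1.** A *smoother of quality $q$* is a nondegenerate centered Gaussian vector $Z$ together with a center $(w,m)$, where $0<m\le n$ and $w\in m\mathcal X$, such that:

1. $\mathbb E_ZF(w+Z,m)\le n$;
2. $\nabla^2F'_Z\preceq G/q$ everywhere, for every admissible $F'$.

A standard Gaussian with center $(x_0/n,1/n)$ is a smoother of quality 1. A smoother remains valid when $G$ increases.

A run takes three inputs: a smoother of quality $q\in[1,T]$, a scale $K\in[q,n]$, and a matrix $B_0$ with $\|B_0\|_G^2\le K^2n$. The matrix $B_0$ describes additional noise that we would like to afford. Define
$$R(w,m,B)=\min_{\Sigma\succ0}\Big\{\mathbb EF(w+\xi_0+Z+B\xi'+\Sigma^{1/2}\xi,\,m)+\frac{\operatorname{tr}\Sigma}{2K^2}-\frac{\ln\det\Sigma}2\Big\}+\frac{\|B-B_0\|_G^2}{2K^2}.$$
Here the expectation is over the noise only. The minimum equals $P(0)$ for the smoothed function
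$$f(z)=\mathbb EF(w+z+\xi_0+Z+B\xi',m).\tag{7}$$
So Lemma 3.2 evaluates $R$, its gradient in $w$, and the matrix $L=L(0)$.

**Claim 5.2.** *The potential has the following properties.*

1. *At the center of the smoother, with $B=0$, we have $R\le4n$.*
2. *If $w\in m\mathcal X$ and $m\le2n$, then $R\ge\mathbb EF(w+\xi_0+B\xi',m)-n\ell\ge F(w,m)-n\ell\ge-2n\ell$.*
3. *$R(w+\theta x,m+\theta,B)\le R(w,m,B)+\theta F(x)$ for all $\theta>0$.*
4. *$R$ is convex in $w$, with Hessian at most $G/q$.*
5. *Let $\Psi=LB+G(B-B_0)/K^2$. Replacing $B$ by $B-\frac q2G^{-1}\Psi$ decreases $R$ by at least $\frac q4\|\Psi\|_{G^{-1}}^2$.*

*Proof.* For item 1, take $\Sigma=I$ and use the Lipschitz property. For item 2, use Jensen's inequality and note that the two explicit terms in $\Sigma$ sum to at least $-n\ln K$. Item 3 is subadditivity.

Convexity in item 4 was shown in Section 3.1. For the remaining assertions, hold $\Sigma$ at its optimum. The resulting upper bound on $R$ has Hessian at most $G/q$ in $w$. Its gradient in $B$ is $\Psi$, and its second derivative in a direction $\Delta$ is at most $(1/q+1/K^2)\|\Delta\|_G^2\le2\|\Delta\|_G^2/q$. ∎

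### 5.2 A Single Run

Set $\theta=\sqrt q/\ell^{30}$ and $\varepsilon=\theta\rho^2/q$, so that $T\theta\varepsilon=n$.

> **Algorithm 1: Run.** Start at the center $(w,m)$ of the smoother, with $B=0$. For $t=0,\dots,T-1$, while driving all probes:
>
> 1. Let $\varphi(x)=\big(R(w+\theta x,m+\theta,B)-R(w,m,B)\big)/\theta$. By Lemma 3.2, compute the tangent $h_t(x)=\varphi(x_t)+\langle g_t,x-x_t\rangle$ and the matrix $L$ at $(w+\theta x_t,m+\theta,B)$.
> 2. Update the posterior, and let $\sigma_t=-h_t(x_{t+1})$.
> 3. If $\varphi(x_t)+\sigma_t/4\le\varepsilon$, *accept* the step: set $(w,m)\gets(w+\theta x_t,m+\theta)$, record $(w,m,B,L)$ and the matrix $\Psi_t=\Psi$ there, and update $B$ as in Claim 5.2(5). Otherwise leave the state unchanged.

Throughout the run, $w\in m\mathcal X$ and $m\le2n$. By Claim 5.2(3), $h_t(X)\le\varphi(X)\le F(X)\le0$. Hence $(-h_t(x_u))_{u\ge t+1}$ is a nonnegative martingale starting at $\sigma_t$.

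In particular $\sigma_t\ge0$, so an accepted step raises $R$ by at most $\theta\varepsilon$. Every state therefore has $R\le5n$. Together with Claim 5.2(2) and $g_t\in[-1,1]^n$, this gives $\sigma_t\le\mathrm{poly}(n)$.

**Lemma 5.3.** *Except with probability $O(\ell^{-4})$, a run accepts $\Omega(T/\ell)$ steps.*

*Proof.* Call step $t$ *good* if
$$\delta_t\le\frac1{100\ell^5}\qquad\text{and}\qquad\Big(\sum_{u>t}\langle g_t,D_u\rangle^2\Big)^{1/2}\le\ell^5\sigma_t.$$
By Lemma 4.3 and Fact 2.5, the expected number of other steps is $O(T/\ell^5)$.

Cut the run into blocks of $C\ell$ steps, for a large constant $C$. Except with probability $O(\ell^{-4})$, at least half of the blocks contain only good steps. We show that each such block contains an accepted step.

Suppose that $t$ and $t+1$ are good and that $t$ is rejected. Both steps use the same $\varphi$. Put $\beta=\langle g_{t+1}-g_t,D_t\rangle\ge0$. Convexity gives
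$$-\sigma_t\le\varphi(x_{t+1})\le-\sigma_t+\beta.\tag{8}$$
Since $\nabla^2\varphi\preceq\theta G/q$, cocoercivity of the gradient gives $\rho^2\|g_{t+1}-g_t\|_{G^{-1}}^2\le\varepsilon\beta$. Also, by (8),
$$|\langle g_{t+1},D_{t+1}\rangle|=|\varphi(x_{t+1})+\sigma_{t+1}|\le\sigma_t+\sigma_{t+1}+\beta.$$
Combining these bounds,
$$\beta\le\delta_t\|g_{t+1}-g_t\|_{V_t}\le\frac{\sqrt{\varepsilon\beta}+(\ell^5+1)(\sigma_t+\sigma_{t+1})+\beta}{100\ell^5}.$$
It follows that $\beta\le(\varepsilon+\sigma_t+\sigma_{t+1})/40$.

If $\sigma_{t+1}\le2\sigma_t+\varepsilon$, then (8) yields $\varphi(x_{t+1})+\sigma_{t+1}/4\le\varepsilon$, and step $t+1$ is accepted. So $\sigma_t+\varepsilon$ doubles at every step of a good block without an acceptance. This is impossible for large $C$, since $\varepsilon\ge1$ and $\sigma_t\le\mathrm{poly}(n)$. ∎

We say that the run *fails* if it accepts fewer steps than Lemma 5.3 promises. Summing the changes in $R$ gives
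$$\sum_{t\text{ accepted}}\big(\theta\sigma_t+q\|\Psi_t\|_{G^{-1}}^2\big)\le4(4n+T\theta\varepsilon+2n\ell)=O(n\ell).$$
So in a run that does not fail, some accepted step satisfies
$$\theta\sigma_t+q\|\Psi_t\|_{G^{-1}}^2\le C'n\ell^2/T,\tag{9}$$
where $C'$ is an absolute constant. The *output* of the run is the record of the first such step.

**Lemma 5.4.** *Consider a run that does not fail.*

1. *Its final state satisfies $F(w/m)=\widetilde O(n/(T\sqrt q))$.*
2. *If $q\le T^3/(n\ell^{80})$ and $K=q\ell^7$, then its output defines a probe, with $f$ as in (7) and $x^\natural=x_t$.*

*Proof.* The final state has $F(w,m)\le5n+n\ell$ and $m=\Omega(\theta T/\ell)$. This proves item 1.

For item 2, the bound on $q$ gives $\eta/\theta\le T^2/n\le1$. Up to a constant, the probe's function $P(v)$ equals $\theta\varphi(x_t+v/\theta)+\|v\|^2/(2K^2)$. By convexity and $\varphi(X)\le0$,
$$\mathcal B_P(\eta(X-x_t),0)\le-\eta h_t(X)+2\eta^2n/K^2=-\eta h_t(X)+2T.$$
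Whether $t$ is the first accepted step satisfying (9) is decided at the end of step $t$. At that time, the nonnegative variable $-h_t(X)$ has conditional expectation $\sigma_t$. Finally, (9) gives
$$\eta\sigma_t=O\big(\ell^{39}\sqrt{qn/T}\big)\le T.\qquad∎$$

## 6 Building Better Smoothers

### 6.1 Doubling the Quality

**Lemma 6.1.** *Given a smoother $Z$ of quality $1\le q\le T^3/(n\ell^{80})$, a smoother of quality $2q$ can be built with $O(\ell^2)$ runs, provided that none of them fails.*

*Proof.* Let $K=q\ell^7$, and let $\kappa$ be a large constant multiple of $\ell^3$. We maintain independent centered Gaussian vectors $\zeta_1,\dots,\zeta_i$ and a subspace $\mathcal V$, with two invariants:

- Each $\zeta_a$ has a center with $w_a\in m_a\mathcal X$, $m_a\le2n$, and $\mathbb EF(w_a+\zeta_a,m_a)=O(n\ell)$.
- For every admissible $F'$, every Hessian $H$ of $F'_{\xi_0+Z+\zeta_1+\dots+\zeta_i}$ satisfies $H\preceq(i\kappa/K)G$ on $\mathcal V$.

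Initially $i=0$ and $\mathcal V=\{0\}$. We repeat the following stage until $\mathcal V=\mathbb R^n$.

**One stage.** Let $j$ be the codimension of $\mathcal V$. Let the columns of $U$ be a $G$-orthonormal basis of its $G$-orthogonal complement. Put $\alpha^2=K^2n/j$ and perform a run with $B_0=\alpha U$. Its output $(w,m,B,L)$ is a probe, and the metric becomes $G'=G+K^2L$.

Define $\bar B=(G')^{-1}GB_0$. Its range is $G'$-orthogonal to $\mathcal V$, and
$$\bar B^\top G'\bar B=\alpha^2\Gamma,\qquad0\prec\Gamma:=U^\top G(G')^{-1}GU\preceq I.$$
Since $B-\bar B=K^2(G')^{-1}\Psi_t$, inequality (9) gives
$$\frac{\|B-\bar B\|_G^2}q\le\frac{K^4\|\Psi_t\|_{G^{-1}}^2}q=O\Big(\frac{K^2n\ell^{16}}T\Big)\le Kn.\tag{10}$$
The last step uses $K\le T/\ell^{73}$. As $\|\bar B\|_{G'}^2\le K^2n$, it follows that $\|B\|_F^2\le4K^2n$.

**Case 1: at least $j/2$ eigenvalues of $\Gamma$ are at least $1/2$.** Apply Lemma 3.4 to $B$ to obtain $\zeta_{i+1}$ and $Q$. With center $(w,m)$, the first invariant follows from Lemma 3.4(1), Claim 5.2(2), and $R\le5n$.

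After adding $\zeta_{i+1}$, every Hessian in the second invariant satisfies both $H\preceq Q$ and $H\preceq G/q$. For $z\in\mathbb R^j$, therefore,
$$\|\bar Bz\|_H^2\le2\|Bz\|_Q^2+\frac2q\|(B-\bar B)z\|_G^2.$$
The right side does not depend on $H$. It is a quadratic form of trace $O(Kn\ell^3)$, by Lemma 3.4(3) and (10). So it is at most $\kappa\alpha^2\|z\|^2/(2K)$ on a subspace of codimension less than $j/4$.

Intersect this subspace with the span of the eigenvectors of $\Gamma$ whose eigenvalues are at least $1/2$. Its image under $\bar B$ is a subspace $\mathcal W$ of dimension greater than $j/4$. It is $G'$-orthogonal to $\mathcal V$, and $H\preceq(\kappa/K)G'$ on it. For $v\in\mathcal V$ and $u\in\mathcal W$,
$$\|v+u\|_H\le\sqrt{\kappa/K}\,\big(\sqrt i\,\|v\|_{G'}+\|u\|_{G'}\big)\le\sqrt{(i+1)\kappa/K}\;\|v+u\|_{G'}.$$
We replace $\mathcal V$ by $\mathcal V\oplus\mathcal W$. The codimension shrinks by a factor $3/4$, so this case occurs $O(\ell)$ times.

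**Case 2: otherwise.** Keep $\mathcal V$ and the noises. The columns of $GU$ span the Euclidean orthogonal complement $\mathcal V^\perp$. In this basis, the forms $G^{-1}$ and $(G')^{-1}$ have matrices $I$ and $\Gamma$.

So the determinant of the inverse metric on $\mathcal V^\perp$ is multiplied by $\det\Gamma\le2^{-j/2}$. In an orthonormal basis this determinant always lies in $[n^{-3j},1]$. Hence this case occurs only $O(\ell)$ times in a row.

**Combining the noises.** After $O(\ell^2)$ stages we have $\mathcal V=\mathbb R^n$ and $i=O(\ell)$. Let $Z'=\xi_0+Z+\sum_a\zeta_a$, and let its center $(w',m')$ be the sum of the centers. By subadditivity, $\mathbb EF(w'+Z',m')=O(n\ell^2)$. Also $m'=O(n\ell)$, and all Hessians are at most $O(\ell^4/K)G$.

Divide $Z'$ and its center by a large constant multiple of $\ell^2$. The cost and the mass become at most $n$. Since admissibility is preserved by rescaling, the Hessian bound grows by the same factor. It becomes $O(\ell^6/K)G\preceq G/(2q)$. ∎

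### 6.2 Piecing the Runs Together

*Proof of Theorem 1.2.* Start with the smoother of quality 1. Apply Lemma 6.1 as long as $q\le T^3/(n\ell^{80})$. Then perform a final run with $K=q$ and $B_0=0$.

There are $O(\ell^3)$ runs, which use $O(T\ell^6)$ rounds in total. By Lemma 5.3, the probability that any of them fails is $O(1/\ell)$. The final quality is at least $\max\{1,T^3/(n\ell^{80})\}$, so Lemma 5.4(1) gives the stated error. The reduction of Section 4.1 completes the proof. ∎

## 7 From Approximate Duals to an Optimal Basis

We first reduce to finding a maximum-weight common *basis*. Add $n$ free elements of weight zero to both matroids and truncate both to rank $n$. Every common independent set then extends to a common basis of the same weight. We continue to write $n$ for the size of the ground set.

Let $\Delta$ be one plus the error in Theorem 1.2. The theorem also minimizes $F+\psi$ over the ball to within $\Delta$, for any explicit convex $\psi$ with polynomial Lipschitz constant. To do so, run it in parallel on the intersections of the ball with $\{\psi\le k\}$, for all relevant integers $k$.

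### 7.1 Finding Faces That Nearly Meet

**Lemma 7.1.** *Suppose that $\Pi(\mathcal M_1)$ and $\Pi(\mathcal M_2)$ are within Euclidean distance $d$, for a given $d\le\mathrm{poly}(n)$. Let $c$ be a polynomially bounded integer vector. With high probability, $\widetilde O(T)$ rounds suffice to find $p$ such that $\Pi(\mathcal M_1^p)$ and $\Pi(\mathcal M_2^{c-p})$ are within distance $d+O(\ell\Delta/\sqrt n)$.*

*Proof.* Let $F$ be as in (1). Then $F(p)\ge-d\|p\|-\|c\|_1$ and $F(0)\le\|c\|_1$. Put $a=2\Delta/\sqrt n$ and $\psi_0(p)=(d+a)\|p\|$. The minimizers of $F+\psi_0$ lie within some distance $r_0=\mathrm{poly}(n)$ of $p_0=0$.

Suppose that the minimizers of $F+\psi_i$ lie within $r_i$ of $p_i$. After translating and rescaling, Theorem 1.2 finds a point $p_{i+1}$ whose value is within $\Delta r_i/\sqrt n=ar_i/2$ of the minimum. Set
$$\psi_{i+1}(p)=\psi_i(p)+a\|p-p_{i+1}\|.$$
Every minimizer of $F+\psi_{i+1}$ lies within $r_{i+1}=r_i/2$ of $p_{i+1}$.

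Stop when $r_i<1/(2n)$, which takes $O(\ell)$ iterations. Let $p^*$ minimize $F+\psi_i$. Since $\psi_i$ is $(d+O(\ell a))$-Lipschitz, $\partial F(p^*)$ contains a vector of at most that norm.

Choose $\tau$ so that every coordinate of $p_i+\tau\mathbf 1$ is at distance at least $1/(2n)$ from the integers. Return
$$p=\lfloor p_i+\tau\mathbf 1\rfloor=\lfloor p^*+\tau\mathbf 1\rfloor.$$
Then $c-p=\lceil c-p^*-\tau\mathbf 1\rceil$. Applying a nondecreasing function to the weights keeps every optimal basis optimal. Hence $\partial F(p)\supseteq\partial F(p^*)$, which proves the lemma. ∎

### 7.2 Eliminating Cycles

A *phase* applies Lemma 7.1 and replaces the two matroids by $\mathcal M_1^p$ and $\mathcal M_2^{c-p}$. The first phase uses the input weights and $d=0$. Each later phase uses independent uniform weights from $\{1,\dots,n^C\}$, for a large constant $C$.

Each current matroid is a direct sum of minors of the original one. Its parts form the common refinement of the level sets used so far. Form a bipartite multigraph whose vertices are the parts of the two matroids, with each element joining its two parts.

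The *cycle space* consists of the vectors $z\in\mathbb R^n$ that sum to zero on every part. It is $\{0\}$ exactly when the graph is a forest.

**Claim 7.2.** *With high probability, each later phase at least halves the dimension of the cycle space.*

*Proof.* Let the dimension be $k\ge1$. Repeatedly delete vertices of degree at most one. All vectors in the cycle space vanish on the deleted edges. The remaining edges form at most $3k$ paths, possibly closed, whose interior vertices have degree two.

A phase only splits vertices. The new cycle space is determined by which paths are split at an interior vertex, and by the new partition of the at most $6k$ path ends. So there are at most $2^{3k}(6k)^{6k}\le(12n)^{6k}$ candidates, all fixed before $c$ is drawn.

The vector $p$ is constant on the new parts of the first matroid, and $c-p$ is constant on those of the second. Hence $c$ is orthogonal to the new cycle space. For a fixed candidate of dimension more than $k/2$, this has probability at most $n^{-Ck/2}$. A union bound finishes the proof. ∎

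**Claim 7.3.** *If the graph is a forest, a largest common independent set can be found in $O(\ell)$ rounds of polynomially many rank queries.*

*Proof.* We need a largest edge set that is independent at every vertex. In each tree, take a centroid $v$. For every edge $e=vu$ that is not a loop of the matroid at $u$, solve the subtree at $u$ twice in parallel. In one copy $e$ is deleted at $u$, and in the other it is contracted. A loop is simply deleted.

The two optima differ by at most one, so using $e$ gains either 0 or 1. At $v$, choose a maximal independent set among the edges of gain 1, and take the corresponding subtree solutions. This needs one round.

The recursion has depth at most $1+\log_2n$ and doubles the number of copies at each level. So the number of queries is polynomial. ∎

### 7.3 Finishing by Augmentation

*Proof of Theorem 1.1.* By Claim 7.2, the graph is a forest after $O(\ell)$ phases. By Lemma 7.1, the final base polytopes contain points $y_1,y_2$ with $\|y_1-y_2\|_1=O(\ell^2\Delta)$.

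The vector $y_1\wedge y_2$ lies in both independence polytopes, and their intersection is integral [Edm70]. So the final matroids have a common independent set whose size is within $O(\ell^2\Delta)$ of their rank. Find one by Claim 7.3, and extend it to bases $B_1,B_2$ of the two final matroids.

These are also bases of $\mathcal M_1^p$ and $\mathcal M_2^{c-p}$ for the first phase, in which $c$ is the input weight vector. By Fact 2.4, another $O(\ell^2\Delta)$ rounds produce a maximum-weight common basis.

The total number of rounds is $\widetilde O(T+\Delta)=\widetilde O(T+n^{3/2}/T^{5/2})$. Take $T=n^{3/7}$. ∎

## 8 Conclusions

Weighted matroid intersection can be solved in $\widetilde O(n^{3/7})$ rounds of rank queries, so its round complexity is polynomially smaller than $\sqrt n$. We have not closed the gap to the $\widetilde\Omega(n^{1/3})$ lower bound. In our accounting, steps of length $q$ in place of $\sqrt q$ would bring the threshold down to $T\approx n^{1/3}$, but our curvature bounds do not permit such steps. It also remains open to achieve our bound with efficient computation between rounds.

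## A Proof of Theorem 1.3

Run the algorithm of Section 7 with $T=\sqrt{n/b(n)}$, so that $\Delta=\widetilde O(n/T)$. Answer each rank query by finding a basis of the queried set. Repeating the basis algorithm in parallel and keeping the largest independent set returned makes its error probability exponentially small. These simulations take $\widetilde O(T\,b(n))$ rounds in total.

The final $O(\ell^2\Delta)$ augmentations use only independence queries, and take one round each. The total is
$$\widetilde O\big(T\,b(n)+n/T\big)=\widetilde O\big(\sqrt{n\,b(n)}\big).$$
With $b(n)=\widetilde O(n^{3/7})$ from [KPS26], this is $\widetilde O(n^{5/7})$. ∎
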